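# Isometries of Wasserstein spaces over arbitrary geodesic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the isometry group of $\mathcal W_p(X)$ for every complete separable geodesic space $X$ and every $1<p<\infty$. No curvature, smoothness, compactness or non-branching assumption is made. Every isometry preserves the set of Dirac masses. Non-trivial isometries exist exactly when $p=2$ and $X$ splits off a line. Kloeckner's example $\mathcal W_2(\mathbb R)$ is the only one with exotic isometries.

## 1. Introduction

Let $\mathcal W_p(X)$ be the space of Borel probability measures on $X$ with finite $p$-th moment, with the Wasserstein distance $W_p$. Isometries are surjective, and products carry the $\ell^2$ metric. An isometry $\Phi$ of $\mathcal W_p(X)$ is *trivial* if $\Phi=\psi_\#$ for some $\psi\in\operatorname{Isom}X$. It is *exotic* if, for some $\mu$, the measure $\Phi\mu$ is not the image of $\mu$ under any isometry of $X$.

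### Known results

Kloeckner [K] proved that
$$\operatorname{Isom}\mathcal W_2(\mathbb R)=\operatorname{Isom}\mathbb R\ltimes\operatorname{Isom}\mathbb R,\qquad \operatorname{Isom}\mathcal W_2(\mathbb R^n)=\operatorname{Isom}\mathbb R^n\ltimes O(n)\quad(n\ge2).$$
The first group contains a flow of exotic isometries. He asked whether any other Polish, or Hadamard, space has exotic isometries, and whether an isometry can fail to preserve the Dirac masses.

The strongest extension we know of is due to Lenze [L]. For a complete connected Riemannian manifold $M\not\cong\mathbb R$ with maximal Euclidean factor $\mathbb R^k$, he proved $\operatorname{Isom}\mathcal W_2(M)=\operatorname{Isom}M\ltimes O(k)$. His proof uses tangent cones, Riemannian orbifolds and the de Rham decomposition.

For other spaces or exponents, results cover particular classes:

- negatively curved geodesically complete Hadamard spaces, for $p=2$ [BK];
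- the line, the interval, Hilbert spaces, tori and spheres [GTV1, GTV2, GTV3];
- compact rank one symmetric spaces [SR];
- rays, and certain half-cylinders and suspensions [CGKS];
- certain finite-dimensional normed spaces [BKTV, BSTV1].

Che, Galaz-García, Kerin and Santos-Rodríguez [CGKS] also showed that $O(H)$ acts on $\mathcal W_2(H\times Z)$ when $H$ is Hilbert and $Z$ is proper. For recent results on non-geodesic spaces, see [BSTV2, S].

### New results

Throughout, $X$ and $Y$ are complete separable geodesic spaces, and $1<p<\infty$.

Such a space splits canonically as $X=H\times Z$, where $H$ is a Hilbert space, possibly $\{0\}$, and $Z$ has no factor $\mathbb R$ (Lemma 11). For $R\in O(H)$, let $\Phi_R\mu$ be the image of $\mu\in\mathcal W_2(X)$ under
$$(h,z)\mapsto(\bar h+R(h-\bar h),z),$$
where $\bar h$ is the mean of the $H$-marginal of $\mu$. The map $\Phi_R$ is an isometry, because every coupling satisfies $\mathbb E|h-h'|^2=|\bar h-\bar h'|^2+\mathbb E|(h-\bar h)-(h'-\bar h')|^2$.

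**Theorem A.** *For every isometry $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ there is an isometry $\psi:X\to Y$ with $\Phi\delta_x=\delta_{\psi(x)}$. Thus $\operatorname{Isom}\mathcal W_p(X)=\operatorname{Isom}X\ltimes\Gamma$, where $\Gamma$ is the group of isometries fixing every Dirac mass. Moreover:*

1. *If $p\ne2$, then $\Gamma$ is trivial.*
2. *If $p=2$ and $X\not\cong\mathbb R$, then $\Gamma=\{\Phi_R:R\in O(H)\}\cong O(H)$.*

The remaining case, $\mathcal W_2(\mathbb R)$, is Kloeckner's theorem.

**Corollary.** *The metric space $\mathcal W_p(X)$ determines $X$ among complete separable geodesic spaces. It has non-trivial isometries if and only if $p=2$ and $X$ has a factor $\mathbb R$. It has exotic isometries if and only if $p=2$ and $X\cong\mathbb R$.*

So the two questions of Kloeckner quoted above have negative answers for geodesic spaces, and in particular for Hadamard spaces. The theorem also covers all separable Banach spaces and their closed convex subsets. For complete Riemannian manifolds it adds all exponents $p\neq2$ to Lenze's theorem.

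Neither $p>1$ nor the geodesic hypothesis can be dropped. The space $\mathcal W_1([0,1])$ has an isometry that does not preserve Dirac masses [GTV1]. Hence so does $\mathcal W_p([0,1],|x-y|^{1/p})$; see [GTV2].

The first assertion of Theorem A follows at once from a metric characterization of Dirac masses. Write $D=W_p^p$.

**Theorem B.** *A measure $\mu\in\mathcal W_p(X)$ is a Dirac mass if and only if for all $\sigma_0,\sigma_1\in\mathcal W_p(X)$ there is $\rho\in\mathcal W_p(X)$ such that*
$$D(\nu,\rho)\le\tfrac12D(\nu,\sigma_0)+\tfrac12D(\nu,\sigma_1)\quad\text{for all }\nu,\text{ with equality for }\nu=\mu.\tag{$*$}$$

The plan of treating Dirac masses, then two-point measures, then a Radon-type reconstruction comes from [K]; see also [BK]. So does the parametrization of weights in Section 5. The potentials $U_\mu$ below are used in [GTV2, GTV3]. For $p=2$, the bracket below is twice the quasilinearization of Berg and Nikolaev [BN].

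## 2. Preliminaries

We use these standard facts [V, Chapters 1 and 4–6]. Optimal couplings exist, and couplings can be glued. A coupling is optimal if and only if its support is cyclically monotone. The function $D$ is convex under linear mixtures of measures. Finitely supported measures are dense.

Put
$$c=d^p,\qquad f_{ab}=c(a,\cdot)-c(b,\cdot),\qquad [ab|uv]=f_{ab}(v)-f_{ab}(u).$$
Then $[ab|uv]=[uv|ab]$ and $[ab|ab]=2c(a,b)$. We say $x$ is *between* $a$ and $b$ if $d(a,x)+d(x,b)=d(a,b)$. Let $M_t(a,b)$ be the set of such $x$ with $d(a,x)=t\,d(a,b)$.

**Lemma 1.** *Suppose $0<t<1$, $W_p(\alpha,\rho)\le tW_p(\alpha,\beta)$ and $W_p(\rho,\beta)\le(1-t)W_p(\alpha,\beta)$. Then there are random points $A,P,B$ with laws $\alpha,\rho,\beta$ such that $P\in M_t(A,B)$ almost surely.*

*Proof.* Glue optimal couplings. Equality holds throughout
$$W_p(\alpha,\beta)\le\|d(A,B)\|_p\le\|d(A,P)+d(P,B)\|_p\le\|d(A,P)\|_p+\|d(P,B)\|_p.$$
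Now use the equality case of Minkowski's inequality. ∎

**Lemma 2.** *Let $a\neq b$.*

*(i) On the points between $a$ and $b$, $f_{ab}$ is a strictly increasing function of $d(a,\cdot)$.*

*(ii) If $x\ne y$, $x$ is between $a$ and $y$, and $f_{ab}(x)>0$, then $f_{ab}(y)>f_{ab}(x)$.*

*Proof.* In (i) the function is $r^p-(d(a,b)-r)^p$. In (ii), put $\ell=d(x,y)$. Since $d(a,x)>d(b,x)$, strict convexity gives
$$f_{ab}(y)\ge(d(a,x)+\ell)^p-(d(b,x)+\ell)^p>f_{ab}(x).\qquad∎$$

**Lemma 3.** *Let $a\ne b$ and $u\ne v$. If $f_{uv}$ is constant on each level set of $f_{ab}$, then it is a strictly monotone function of $f_{ab}$. This function is increasing exactly when $f_{ab}(u)<f_{ab}(v)$.*

In this case we call the pairs $(a,b)$ and $(u,v)$ *parallel*.

*Proof.* Write $f_{uv}=h\circ\tau$ with $\tau=f_{ab}$. Necessarily $\tau(u)\ne\tau(v)$. Exchanging $a$ and $b$ if needed, assume $\tau(u)<\tau(v)$.

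Along a geodesic from $u$ to $v$, $f_{uv}$ strictly increases. So $\tau$ is injective there, hence increasing, and $h$ strictly increases on $[\tau(u),\tau(v)]$.

Let $\tau(v)\le r<r'$ be values of $\tau$. A geodesic from $u$ to a point of level $r'$ meets the levels $\tau(v),r,r'$ in this order. Since $h(\tau(v))=c(u,v)>0$, Lemma 2(ii) gives $h(r)<h(r')$. Values below $\tau(u)$ are treated symmetrically, using geodesics from $v$. ∎

### Covariance

Define
$$U_\mu(x)=D(\delta_x,\mu),\qquad K(\mu,\nu)=\iint c\,d\mu\,d\nu-D(\mu,\nu)\ge0.$$
Let $\mu^\perp=\{\sigma:K(\mu,\sigma)=0\}$. Let $(ab)^\perp$ be the set of measures on whose support $f_{ab}$ is constant. Then
$$\mu^\perp=\bigcap_{a,b\in\operatorname{supp}\mu}(ab)^\perp.\tag{1}$$
Indeed, if the product coupling is optimal, cyclical monotonicity makes all brackets between the two supports vanish. Conversely, if they vanish, then $c(x,y)$ has the form $g(x)+h(y)$ on the product of the supports, so all couplings have the same cost.

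For $0<s<1$ write $\omega(a,b;s)=s\delta_a+(1-s)\delta_b$. Let $Q$ be the quantile function of $f_{ab}$ under $\sigma$. An optimal coupling sends to $a$ the fraction $s$ of $\sigma$ on which $f_{ab}$ is smallest. Hence
$$D(\omega(a,b;s),\sigma)=U_\sigma(b)+\int_0^sQ.\tag{2}$$
Let $N_g(\sigma)$ denote the Stieltjes measure on $(0,1)$ of the quantile function of $g$ under $\sigma$. Let $G(s,t)=\min(s,t)-st$. Then (2) gives
$$K(\omega(a,b;s),\sigma)=s\int_0^1Q-\int_0^sQ=\int G(s,\cdot)\,dN_{f_{ab}}(\sigma).\tag{3}$$
This function of $s$ determines $N_{f_{ab}}(\sigma)$, which is minus its second derivative.

**Lemma 4.** *An isometry $\Phi$ of $\mathcal W_p(X)$ that fixes all measures supported on at most two points is the identity.*

*Proof.* Let $\sigma$ have finite support $S$. By (2), every $f_{ab}$ has the same law under $\sigma$ and $\Phi\sigma$.

Fix $z\in X$. For $x\ne z$, the closed set $\{f_{xz}=c(x,z)\}$ is nowhere dense, by Lemma 2(ii) applied along geodesics from $x$. Choose $b$ outside these sets for all $x\in S\setminus\{z\}$. By symmetry of the bracket, $f_{zb}(x)\ne f_{zb}(z)$ for all such $x$.

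Taking $z\notin S$ shows that $\operatorname{supp}\Phi\sigma\subset S$. Taking $z\in S$ then shows that the masses at $z$ agree. So $\Phi\sigma=\sigma$, and we conclude by density. ∎

## 3. Proof of Theorem B

A Dirac mass satisfies $(*)$ with $\rho=(\sigma_0+\sigma_1)/2$.

Conversely, suppose that $\mu$ has property $(*)$ and that $z\ne z'$ belong to $\operatorname{supp}\mu$. Put $\tau=f_{zz'}$. We derive a contradiction. The main step constructs pairs $\sigma_0,\sigma_1$ for which $(*)$ forces $\rho$ to be close to their linear mixture.

**Lemma 5.** *Suppose that $[a_1a_2|u_1u_2]=0$ and that, for all small $t>0$,*
$$\sup\tau(M_t(a_1,u_1))<\inf\tau(M_t(a_1,u_2)).\tag{4}$$
*Then $\tau(a_1)=\tau(a_2)$.*

*Proof.* Suppose not. Then $a_1\neq a_2$, and $u_1\ne u_2$ by (4). Put $M_{ij}=M_t(a_i,u_j)$ and $M_i=M_{i1}\cup M_{i2}$; we call $i$ the row index. Fix $t$ so small that (4) holds, that $\tau(M_1)$ and $\tau(M_2)$ lie in disjoint closed intervals, and that
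$$c(m,m')\ge2\max_i(\operatorname{diam}M_i)^p\qquad(m\in M_1,\ m'\in M_2).\tag{5}$$
Let $\kappa_i=\inf\{c(m,m'):m\in M_{i1},\,m'\in M_{i2}\}$ and $\kappa=\kappa_1+\kappa_2$. Since $\tau$ is Lipschitz on bounded sets, (4) gives $\kappa>0$.

For $\varepsilon>0$ choose $m_{ij}\in M_{ij}$ with $c(m_{i1},m_{i2})\le\kappa_i+\varepsilon$. For a probability vector $\pi=(\pi_{ij})$ put $\rho_\pi=\sum\pi_{ij}\delta_{m_{ij}}$. Let $\eta_{ij}=(-1)^{i+j}$.

*Step 1. If $w>0$ and $\pi\pm w\eta\ge0$, then*
$$D(\mu,\rho_{\pi+w\eta})+D(\mu,\rho_{\pi-w\eta})-2D(\mu,\rho_\pi)\to0\qquad(\varepsilon\to0).\tag{6}$$

Let $\rho$ be given by $(*)$ for the pair $\rho_{\pi\pm w\eta}$. It suffices to prove $D(\rho,\rho_\pi)\to0$.

Put $\alpha=\sum\pi_{ij}\delta_{a_i}$ and $\beta=\sum\pi_{ij}\delta_{u_j}$. All couplings of $\alpha$ and $\beta$ have the same cost. So both measures $\rho_{\pi\pm w\eta}$ satisfy the hypothesis of Lemma 1, and by $(*)$ so does $\rho$. Thus $\rho$ is the law of a point $P\in M_L$, where the random label $L=(I,J)$ has law $\pi+s\eta$ for some real $s$.

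Glue on labels $L^\pm$ of laws $\pi\pm w\eta$ so that the couplings $(m_{L^\pm},P)$ are optimal. Put $C^\pm=c(m_{L^\pm},P)$. By $(*)$,
$$\mathbb EC^\pm\le\tfrac12D(\rho_{\pi+w\eta},\rho_{\pi-w\eta})\le w(\kappa+2\varepsilon).$$
Let $h_{ij}=\kappa_i$ for $i\ne j$, and $h_{ii}=0$. Define
$$T^-=C^--(h_{L^-}-h_L),\qquad T^+=C^+-(h_L-h_{L^+}).$$
Both are nonnegative, by the definition of $\kappa_i$ within a row and by (5) across rows. The two subtracted terms have expectations $(w+s)\kappa$ and $(w-s)\kappa$. Therefore
$$|s|\le2w\varepsilon/\kappa,\qquad\mathbb E(T^++T^-)\le4w\varepsilon.$$
If $I=J$, then $T^+\ge C^+$. If $I\ne J$, then $T^-\ge C^-/2$, again using (5) across rows. Hence $\mathbb E\min(C^+,C^-)\le8w\varepsilon$.

For either sign we have $d(P,m_L)\le2(C^\pm+\varepsilon)^{1/p}$. This is clear if $L^\pm=L$, and it follows from (5) if the rows differ. In the remaining case, $c(m_{L^\pm},m_L)\le\kappa_I+\varepsilon\le C^\pm+\varepsilon$, and the triangle inequality applies.

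Consequently $D(\rho,\rho_{\pi+s\eta})=O(\varepsilon)$. Since $s=O(\varepsilon)$, this proves (6).

*Step 2. Passage to the limit.* Along a sequence $\varepsilon\to0$, the functions $c(\cdot,m_{ij})$ converge pointwise to continuous functions $g_{ij}$. Indeed, $X$ is separable, and these functions are uniformly bounded and uniformly Lipschitz on bounded sets. For $\nu\in\mathcal W_p(X)$ define
$$\Theta_\nu(\pi)=\inf\{\mathbb E\,g_L(P):P\sim\nu,\ L\sim\pi\}.$$
This is jointly convex in $(\nu,\pi)$. By dominated convergence and (6), $\Theta_\mu$ is affine on every segment of the simplex parallel to $\eta$.

Its slope along $\eta$ is a single constant $k$ on the open simplex. To see this, mollify. The Hessian is then positive semidefinite and its quadratic form vanishes on $\eta$, so the Hessian annihilates $\eta$.

*Step 3. Reduction to two atoms.* Suppose $\mu=r\nu+(1-r)\nu'$, with probability measures $\nu,\nu'$ and $0<r<1$. Let $\psi\in\mathbb R^4$ be a subgradient of $\Theta_\nu$ at an interior point $\pi$, so that $\pi$ minimizes $\Theta_\nu-\langle\psi,\cdot\rangle$. Let $\pi'$ minimize $\Theta_{\nu'}-\langle\psi,\cdot\rangle$.

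The minimum value
$$\min\big(\Theta_\nu-\langle\psi,\cdot\rangle\big)=\int\min_{ij}(g_{ij}-\psi_{ij})\,d\nu$$
is linear in $\nu$. By joint convexity, the interior point $r\pi+(1-r)\pi'$ therefore minimizes $\Theta_\mu-\langle\psi,\cdot\rangle$. Hence $\langle\psi,\eta\rangle=k$. As this holds for all such subgradients, $\Theta_\nu$ is affine along $\eta$ in the open simplex.

Apply this to mixtures of the normalized restrictions of $\mu$ to small balls about $z$ and $z'$, and shrink the balls. We find that $\Theta_\nu$ is affine along $\eta$ for every $\nu=\omega(z,z';\lambda)$.

Put $\tau_{ij}=g_{ij}(z)-g_{ij}(z')=\lim\tau(m_{ij})$. As in (2),
$$\Theta_\nu(\pi)=\sum\pi_{ij}g_{ij}(z')+\int_0^\lambda Q_\pi,$$
where $Q_\pi$ is the quantile function of $\sum\pi_{ij}\delta_{\tau_{ij}}$. Take $\pi_{ij}=\frac14+s\eta_{ij}$ with $|s|<\frac14$. Take $\lambda=\frac14$ if $\tau(M_1)$ lies below $\tau(M_2)$, and $\lambda=\frac34$ otherwise. Then $\Theta_\nu(\pi)$ is an affine function of $s$ plus $(\tau_{12}-\tau_{11})\max(-s,0)$. Since $\tau_{11}<\tau_{12}$ by (4), it is not affine. This is a contradiction. ∎

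**Lemma 6.** *Let $a\ne z$ be between $z$ and $u$. Assume that $\tau(a)>0$, or that $u$ is between $z$ and $z'$. Then $f_{zu}(y)=f_{zu}(a)$ implies $\tau(y)=\tau(a)$.*

*Proof.* We apply Lemma 5 to $(a_1,a_2,u_1,u_2)=(a,y,z,u)$, and must check (4). In the second case it follows from Lemma 2(i).

In the first case, $\tau\ge\tau(a)$ on $M_t(a,u)$ by Lemma 2(ii). Put $A=d(z,a)$ and $B=d(z',a)$, so $A>B$. On $M_t(a,z)$, for small $t$,
$$\tau\le(A-tA)^p-|B-tA|^p<A^p-B^p=\tau(a).\qquad∎$$

We now finish the proof of Theorem B. Let $\ell=d(z,z')$.

*(a) The function $\tau$ is locally injective on $\{\tau>0\}$.* Let $y\ne u$ be close to a point where $\tau>0$, with $d(z,y)\le d(z,u)$. Then $f_{zu}(y)$ is smaller than $f_{zu}(u)$ and close to it. So a geodesic from $z$ to $u$ contains a point $a\ne u$, close to $u$, with $f_{zu}(a)=f_{zu}(y)$. In particular $\tau(a)>0$. Lemmas 6 and 2(ii) give $\tau(y)=\tau(a)<\tau(u)$.

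*(b) There is a point $x$ with $\tau(x)=0$ and $d(z,x)>\ell/2$.* Let $\rho$ be given by $(*)$ for $\delta_z,\delta_{z'}$. Then $U_\rho\le\frac12(c(z,\cdot)+c(z',\cdot))$, so
$$D(\mu,\rho)\le\int U_\rho\,d\mu\le\tfrac12D(\mu,\delta_z)+\tfrac12D(\mu,\delta_{z'})=D(\mu,\rho).$$
Thus $K(\mu,\rho)=0$, and by continuity $U_\rho(z)=U_\rho(z')=\ell^p/2$. By (1), $\tau$ is constant on $\operatorname{supp}\rho$, with value $U_\rho(z)-U_\rho(z')=0$. Since $\ell^p/2>(\ell/2)^p$, some $x\in\operatorname{supp}\rho$ works.

*(c) Contradiction.* Let $\gamma:[0,\ell]\to X$ be a unit speed geodesic from $z$ to $z'$. For $r<\ell$ close to $\ell$, the number $f_{z\gamma(r)}(x)$ is close to $0$. It therefore equals $f_{z\gamma(r)}(a)$ for some $a\in\gamma((0,r))$. Lemma 6 gives $\tau(a)=0$, so $a=\gamma(\ell/2)$. Hence
$$d(\gamma(r),x)^p=(r-\ell/2)^p+g,\qquad g=c(z,x)-(\ell/2)^p>0.$$
So $r\mapsto d(\gamma(r),x)$ has derivative in $(0,1)$ at these $r$.

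By (a) and the strict monotonicity of $\tau\circ\gamma$, a neighbourhood of $\gamma(r)$ in $X$ is contained in $\gamma$. A geodesic from $\gamma(r)$ to $x$ therefore starts along $\gamma$, which forces that derivative to be $\pm1$. This contradiction proves Theorem B. ∎

## 4. Two-point measures are preserved

From now on $\Phi\in\Gamma$, so $U_{\Phi\mu}=U_\mu$. We have $\iint c\,d\mu\,d\nu=\int U_\mu\,d\nu=\int U_\nu\,d\mu$. Replacing one measure at a time by its image gives
$$K(\Phi\mu,\Phi\nu)=K(\mu,\nu).\tag{7}$$

By Lemma 3, an inclusion $(ab)^\perp\subset(uv)^\perp$ with $a\ne b$ and $u\neq v$ forces the pairs to be parallel and the two sets to be equal. With (1), this shows:

> **(P)** If $\mu^\perp=(ab)^\perp$ with $a\neq b$, then every pair of distinct points of $\operatorname{supp}\mu$ is parallel to $(a,b)$. In particular $f_{ab}$ is injective on $\operatorname{supp}\mu$.

Fix $a\ne b$, and choose $u\ne v$ in the support of $\Phi\omega(a,b;\frac12)$. Then $\Phi((ab)^\perp)\subset(uv)^\perp$. In the same way, $\Phi^{-1}((uv)^\perp)\subset(a'b')^\perp$ for some $a'\ne b'$. These inclusions must be equalities, so
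$$\Phi((ab)^\perp)=(uv)^\perp.\tag{8}$$
Put $\tau=f_{ab}$ and $F=f_{uv}$. The situation is symmetric under exchanging $\Phi$ with $\Phi^{-1}$ and $\tau$ with $F$.

**Lemma 7.** *Fix $\lambda\in(0,1)$. For $\tau(x)\le\tau(y)$ put $N_{xy}=N_F(\Phi\omega(x,y;\lambda))$. Then $N_{xy}=0$ if and only if $\tau(x)=\tau(y)$. Moreover,*
$$N_{xz}=N_{xy}+N_{yz}\qquad\text{whenever }\tau(x)\le\tau(y)\le\tau(z).$$
*Thus $N_{xy}$ depends only on the interval $[\tau(x),\tau(y)]$, and increases with that interval.*

*Proof.* The first assertion is (8). Put $\mu_s=\Phi^{-1}\omega(u,v;s)$. By (3) and (7),
$$\int G(s,\cdot)\,dN_{xy}=\int G(\lambda,\cdot)\,dN_{f_{xy}}(\mu_s).$$
Let $m,m'\in\operatorname{supp}\mu_s$ with $\tau(m)<\tau(m')$. By (P),
$$f_{xy}(m')-f_{xy}(m)=f_{mm'}(y)-f_{mm'}(x)\ge0.$$
So $f_{xy}$ and $f_{yz}$ are nondecreasing functions of $\tau$ on $\operatorname{supp}\mu_s$. Their quantile functions therefore add up to that of $f_{xz}=f_{xy}+f_{yz}$. This holds for every $s$, which gives the result. ∎

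**Proposition 8.** *The measure $\nu=\Phi\omega(a,b;\lambda)$ is supported on exactly two points.*

*Proof.* The measure $\nu$ is not a Dirac mass. Let $S=\operatorname{supp}\nu$. By (P), all pairs of distinct points of $S$ are parallel to $(u,v)$. Order $S$ by $F$.

*Step 1. $S$ is isometric, preserving the order, to a closed subset of $\mathbb R$.* Let $y_1<y_2<y_3$ be points of $S$. Choose $x$ on a geodesic from $y_1$ to $y_3$ with $F(x)=F(y_2)$. By parallelism, $c(y,x)-c(y,y_2)$ is independent of $y\in S$. Taking $y=y_2$ shows that it is nonnegative. Thus
$$d(y_1,y_3)=d(y_1,x)+d(x,y_3)\ge d(y_1,y_2)+d(y_2,y_3).$$
So $y_2$ is between $y_1$ and $y_3$. Since $S$ is complete, the claim follows.

*Step 2. Truncations.* For $w\in S$, let $\nu_w^-$ and $\nu_w^+$ be the images of $\nu$ under $\min(\cdot,w)$ and $\max(\cdot,w)$.

Given any $\sigma$, couple $B\sim\nu$ and $P\sim\sigma$ so that $F(B)$ and $F(P)$ are nondecreasing functions of one uniform variable. We have $[yy'|xx']\ge0$ whenever $y\le y'$ in $S$ and $F(x)\le F(x')$. Undoing inversions one at a time shows that this coupling is cyclically monotone, hence optimal. The same applies with $\min(B,w)$ or $\max(B,w)$ in place of $B$.

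Now integrate the identity
$$c(y,x)+c(w,x)=c(\min(y,w),x)+c(\max(y,w),x)$$
against this coupling and against the product coupling. Subtracting gives
$$K(\nu,\sigma)=K(\nu_w^-,\sigma)+K(\nu_w^+,\sigma).$$
Take $\sigma=\Phi\omega(a,b;s)$ for all $s$. By (3) and (7),
$$N_\tau(\omega(a,b;\lambda))=N_\tau(\Phi^{-1}\nu_w^-)+N_\tau(\Phi^{-1}\nu_w^+).$$
The left side is a multiple of $\delta_\lambda$, so both terms on the right are too. A truncation $\nu'$ that is not a Dirac mass satisfies $\nu'^\perp=(uv)^\perp$. By (8) and (P), it therefore has the form
$$\nu'=\Phi\omega(a',b';\lambda),\qquad\tau(a')<\tau(b').\tag{9}$$

*Step 3. Contracting the truncations.* Suppose $S$ has at least three points. Take a point of $S$ lying strictly between two others, and let $w_1\le w_2$ be the least and greatest points of $S$ in a small closed interval around it. Then
$$0<s_1:=\nu\{y<w_1\}<s_2:=\nu\{y\le w_2\}<1.$$
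Put $\nu_1=\nu_{w_1}^-$, $\nu_2=\nu_{w_2}^+$, $J_1=(0,s_1]$ and $J_2=[s_2,1)$. Under $\nu_i$, any strictly increasing function has a quantile function whose Stieltjes measure is nonzero and concentrated on $J_i$.

Let $O_i\subset\mathbb R$ be the union of the open intervals $(\tau(x),\tau(y))$ for which $N_{xy}$ is concentrated on $J_i$. By Lemma 7, the open sets $O_1$ and $O_2$ are disjoint.

Fix $i$ and $o\in S$, and write $\nu_i$ as in (9). Let $a_t,b_t$, for $0\le t\le1$, be constant speed geodesics from $o$ to $a',b'$. Put $\omega_t=\omega(a_t,b_t;\lambda)$. By Lemma 1, $\Phi\omega_t$ is the law of a point $P\in M_t(o,B)$ with $B\sim\nu_i$.

For $t>0$, $F(P)$ is a strictly increasing function of $B$. Indeed, given $y,y'\in S$, choose $y_-<y_+$ in $S$ with $y_-\le o,y,y'\le y_+$. Every point of $M_t(o,y)$ is between $y_-$ and $y_+$, at distance $(1-t)d(y_-,o)+t\,d(y_-,y)$ from $y_-$. The same holds for $y'$. Now apply Lemma 2(i) to $f_{y_-y_+}$, of which $F$ is a strictly increasing function.

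It follows that $N_F(\Phi\omega_t)$ is nonzero and concentrated on $J_i$ for $0<t\le1$. By (8), $\tau(a_t)\ne\tau(b_t)$, and by continuity $\tau(a_t)<\tau(b_t)$. Hence $\int\tau\,d\omega_t\in O_i$.

This mean is continuous in $t$ and tends to $\tau(o)$ as $t\to0$. At $t=1$ it equals $\int\tau\,d\nu_i$, because $\int\tau\,d\sigma=U_\sigma(a)-U_\sigma(b)$ is invariant under $\Phi$.

Let $I_i$ be the component of $O_i$ containing $\int\tau\,d\nu_i$. We have shown that $\tau(S)\subset\overline{I_1}\cap\overline{I_2}$. Since $I_1$ and $I_2$ are disjoint open intervals, $\tau$ is constant on $S$, equal to their common endpoint. This contradicts $\int\tau\,d\nu_1\in I_1$. ∎

## 5. Linearization

Let $V$ be the space of continuous real functions on $X$ modulo constants. Identify $x\in X$ with the class of $c(x,\cdot)$. This identification is injective, and $a-b=f_{ab}$.

Let $V_0$ be the span of these differences. The formula
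$$\langle f,x-y\rangle=\tfrac12\big(f(y)-f(x)\big)$$
defines a symmetric bilinear form on $V_0$, by symmetry of the bracket. The form may be indefinite, but it is nondegenerate, and
$$\langle b-a,y-x\rangle=\tfrac12[ab|xy],\qquad\langle x-y,x-y\rangle=c(x,y).$$
If $x_n\to x$ in $X$, then $\langle f,x_n-x\rangle\to0$ for every $f\in V_0$. We use this, with nondegeneracy, to identify limits.

For $q\in\mathbb R$ write $\omega[a,b;q]=\omega\big(a,b;\frac{e^q}{2\cosh q}\big)$. Then $\omega[b,a;-q]=\omega[a,b;q]$. By (3),
$$K(\omega[a,b;q],\omega[x,y;r])=\frac{[ab|xy]\,e^{-|q-r|}}{4\cosh q\cosh r}\qquad\text{if }[ab|xy]\ge0.\tag{10}$$

**Proposition 9.** *There are a linear bijection $R$ of $V_0$ preserving the form, and numbers $\theta_{ab}$ for $a\ne b$, with the following properties.*

*(i) $\theta_{ba}=-\theta_{ab}$, and $\theta_{xy}=\theta_{ab}$ whenever $[ab|xy]>0$.*

*(ii) If $q'=q+\theta_{ab}\ne0$, then $\Phi\omega[a,b;q]=\omega[a',b';q']$, where*
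$$\frac{b'-a'}{\cosh q'}=\frac{R(b-a)}{\cosh q}.$$

*Proof.* Fix $a,b,u,v$ as in (8). For $\tau(x)<\tau(y)$, Proposition 8 shows that $N_{xy}$ is concentrated at a single point. By Lemma 7 this point is independent of $x,y$, since any two intervals $[\tau(x),\tau(y)]$ lie in a third. Thus there is $\varphi:\mathbb R\to\mathbb R$ such that, whenever $\tau(x)<\tau(y)$,
$$\Phi\omega[x,y;q]=\omega[x',y';\varphi(q)]\quad\text{with }F(x')<F(y').\tag{11}$$
The same argument for $\Phi^{-1}$ shows that $\varphi$ is bijective and that $\Phi^{-1}$ acts in the same way through $\varphi^{-1}$.

Apply (7) and (10) to $\omega[a,b;q]$ and $\Phi^{-1}\omega[u,v;\varphi(r)]$. Both brackets that occur are positive. One depends only on $r$, and the other only on $q$. Taking logarithms gives
$$|q-r|-|\varphi(q)-\varphi(r)|=A(q)+B(r)$$
for some functions $A,B$. The left side is symmetric and vanishes on the diagonal, so both sides vanish identically. Hence $\varphi$ is an isometry of $\mathbb R$. Exchanging $u$ and $v$ replaces $\varphi$ by $-\varphi$, so we may assume $\varphi(q)=q+\theta_{ab}$.

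The unordered weights of $\Phi\omega[a,b;q]$ determine $|q+\theta_{ab}|$ for every $q$, and hence determine $\theta_{ab}$. Together with (11), this gives (i).

When $q'\ne0$ the two weights differ, so the ordered pair $(a',b')$ in (ii) is unique. Put
$$R_{ab}(q)=\frac{\cosh q}{\cosh q'}(b'-a').$$
We claim that
$$\langle R_{ab}(q),R_{xy}(r)\rangle=\langle b-a,y-x\rangle.\tag{12}$$
If $[ab|xy]>0$, then $[a'b'|x'y']>0$ by (11) and (P), and (12) follows from (7) and (10). If $[ab|xy]=0$, both sides vanish by (1) and (7). The negative case follows from $R_{yx}(-r)=-R_{xy}(r)$.

By Proposition 8 for $\Phi^{-1}$, every two-point measure is the image of a two-point measure. So the vectors $R_{xy}(r)$ span $V_0$. By (12) and nondegeneracy, $R_{ab}(q)$ is independent of $q$, and $b-a\mapsto R_{ab}$ extends to a linear map $R$. This map preserves the form, so it is injective, and it is onto. ∎

**Lemma 10.** *If some $\theta_{ab}\ne0$, then $p=2$ and $X\cong\mathbb R$.*

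*Proof.* Let $x,y,z$ be distinct points, with $xz$ a longest side of the triangle they form. Then $[xz|xy]>0$ and $[xz|yz]>0$, so $\theta_{xy}=\theta_{xz}=\theta_{yz}$. It follows that no $\theta_{xy}$ vanishes, and that "$x\prec y$ if $\theta_{xy}>0$" defines a total order.

By Proposition 9(i), $\theta$ is locally constant. Hence the sets $\{x:x\prec y\}$ and $\{x:y\prec x\}$ are open. If $x\prec y\prec z$, every geodesic from $x$ to $z$ must therefore pass through $y$. So $X$ is isometric to a closed interval of $\mathbb R$, possibly unbounded.

Suppose $p\ne2$. As $q$ varies in Proposition 9(ii), the functions $f_{a'b'}$ are proportional modulo constants, whereas
$$c(a',b')=\Big(\frac{\cosh q'}{\cosh q}\Big)^2c(a,b)$$
is not constant. In the real coordinate on $X$, let $a',b'$ be the points $m\pm r$, and put $f=f_{a'b'}$. Then $m$ is the only interior zero of $f''$, and
$$f'''(m)/f'(m)=(p-1)(p-2)/r^2.$$
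So the proportionality class of $f$ determines $r$, a contradiction. Thus $p=2$.

Now $\Phi$ preserves $U_\mu$, hence the mean $m$ and the standard deviation $\varsigma$ of each measure. The space $V_0$ is one-dimensional, so $R=\pm1$. For $a<b$, the left atom of $\omega[a,b;q]$ is $m-\varsigma e^{-q}$. The map $\Phi$ replaces the parameter $q$ of the left atom by $\chi(q)=\pm(q+\theta)$, with a fixed sign and a fixed $\theta\ne0$.

Suppose $X$ has an endpoint, say $\min X=0$. Taking $a=0$ gives $\chi(q)\ge q$ for all $q$. The same argument for $\Phi^{-1}$ gives $\chi^{-1}(q)\ge q$. Then $\chi$ is the identity, contradicting $\theta\neq0$. Hence $X=\mathbb R$. ∎

## 6. The Hilbert factor and the end of the proof

For finite-dimensional spaces, the splitting in the next lemma is part of the de Rham theorem of Foertsch and Lytchak [FL]. We need its description inside $V_0$.

**Lemma 11.** *Let $p=2$ and $H=\{\xi\in V_0:X+\xi=X\}$. Then $H$ is a Hilbert space under $\langle\cdot,\cdot\rangle$, and $V_0=H\oplus H^\perp$. Fix $o\in X$ and put $Z=\{x\in X:x-o\in H^\perp\}$. Then $(h,z)\mapsto z+h$ is an isometry $H\times Z\to X$. Up to the base point, this is the unique splitting of $X$ into a Hilbert space and a space with no factor $\mathbb R$.*

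*Proof.* The set $H$ is a group, and $\langle\xi,\xi\rangle=d(x,x+\xi)^2$ for $\xi\in H$.

*Scalar multiples.* Let $0\ne\xi\in H$ and $\ell^2=\langle\xi,\xi\rangle$. The function
$$k(x,y)=d(x,y)^2-\langle x-y,\xi\rangle^2/\ell^2$$
is unchanged when $\xi$ is added to either argument. Let $z\in X$, $0<t<1$ and $y\in M_t(z,z+\xi)$. Put $\zeta=y-z-t\xi$. Polarization gives $\langle\zeta,\xi\rangle=\langle\zeta,\zeta\rangle=0$.

For $x\in X$ and $n\in\mathbb N$, the inequality $d(x-n\xi,y)\le d(x-n\xi,z)+t\ell$ reads
$$\sqrt{(A+t\ell)^2+k(x,y)}\le\sqrt{A^2+k(x,z)}+t\ell,\qquad A=n\ell+\langle z-x,\xi\rangle/\ell.$$
Comparing the terms of order $1/A$ as $n\to\infty$ gives $k(x,y)\le k(x,z)$. The same argument with $(y,z+\xi)$ in place of $(z,y)$ gives the reverse inequality. Hence
$$0=k(x,y)-k(x,z)=2\langle z-x,\zeta\rangle\quad\text{for all }x,$$
so $\zeta=0$. Thus $z+t\xi\in X$ for all $z$, and $H$ is a vector space.

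*Completeness.* If $(\xi_n)$ is Cauchy in $H$, then $x\pm\xi_n$ converges in $X$ for each $x$. With $\xi=\lim(o+\xi_n)-o$, the limits are $x\pm\xi$. So $\xi\in H$ and $\xi_n\to\xi$.

*Splitting.* Since $d(x,y+t\xi)^2\ge0$ for all real $t$, we have $|\langle x-y,\xi\rangle|\le d(x,y)\,|\xi|$. The Riesz theorem gives $V_0=H\oplus H^\perp$, and the product decomposition follows.

*Uniqueness.* Let $X=H'\times Z'$ be any splitting with $H'$ Hilbert. Translating a point by $h_0\in H'$ adds to it the fixed element of $V_0$ given by the function $(h,z)\mapsto-2\langle h_0,h\rangle$. Thus $H'$ is a closed subspace of $H$, and $Z'\cong(H\ominus H')\times Z$. This shows both that $Z$ has no factor $\mathbb R$ and that the splitting is unique. ∎

**Proof of Theorem A.** The first assertion follows from Theorem B. Let $\Phi\in\Gamma$, and exclude the case $p=2$, $X\cong\mathbb R$. By Lemma 10, all $\theta_{ab}$ vanish.

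The class in $V$ of the potential of $\omega(a,b;\lambda)$ is $\lambda a+(1-\lambda)b$, and $\Phi$ preserves it. Together with Proposition 9, this shows that for $\lambda\ne\frac12$ we have $\Phi\omega(a,b;\lambda)=\omega(a',b';\lambda)$, where
$$a'=a+(1-\lambda)\xi,\qquad b'=a+R(b-a)+(1-\lambda)\xi,\qquad\xi=(I-R)(b-a).\tag{13}$$

*Case $p\ne2$.* Suppose some $\xi$ in (13) is nonzero. Varying $\lambda$, we find distinct $x,y\in X$ whose average $m=(x+y)/2$ in $V$ also lies in $X$. By bilinearity,
$$c(o,m)=\tfrac12c(o,x)+\tfrac12c(o,y)-\tfrac14c(x,y)\qquad(o\in X).$$
Taking $o=x$ and $o=y$, the triangle inequality gives $1\le2\cdot4^{-1/p}$, so $p\ge2$. Taking $o\in M_{1/2}(x,y)$ gives $0\le2^{-p}-\frac14$, so $p\le2$. This is a contradiction.

Hence $R=I$. By (13) and continuity, $\Phi$ fixes all two-point measures. Lemma 4 gives $\Phi=\mathrm{id}$.

*Case $p=2$.* As $\lambda\to1$, the points $b'$ in (13) form a Cauchy family in $X$. Its limit is $a+R(b-a)$. So the affine map $R_a(x)=a+R(x-a)$ sends $X$ into $X$. The same argument for $\Phi^{-1}$, whose linear map is $R^{-1}$, shows that $R_a(X)=X$.

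The map $R_aR_b^{-1}$ is the translation by $(I-R)(a-b)$, and it preserves $X$. By Lemma 11,
$$(I-R)V_0\subset H,$$
and likewise for $R^{-1}$. Hence $R(H)=H$, and so $R(H^\perp)=H^\perp$. For $f\in H^\perp$ we get $f-Rf\in H\cap H^\perp=\{0\}$. Thus $R$ is an orthogonal transformation of $H$, extended by the identity on $H^\perp$.

Formula (13) now says that $\Phi$ agrees with $\Phi_{R|_H}$ on two-point measures, the weight $\frac12$ being covered by continuity. Lemma 4, applied to $\Phi_{R|_H}^{-1}\Phi$, gives $\Phi=\Phi_{R|_H}$.

Conversely, every $\Phi_R$ with $R\in O(H)$ belongs to $\Gamma$. The map $R\mapsto\Phi_R$ is a homomorphism, and (13) shows that it is injective. ∎
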